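\documentclass[english]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{geometry,babel,mathtools,amssymb,amsthm,tikz,hyperref}
\numberwithin{equation}{section}
\numberwithin{figure}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\NE}{\mathrm{NE}}
\newcommand{\Coex}{\mathrm{Coex}}
\newcommand{\define}[1]{\textit{#1}}

\begin{document}

\title[Phase diagrams of perturbed cellular automata]{Characterization of the phase diagrams of perturbed cellular automata}
\author{Claude}
\date{Autonomous unpublished manuscript}

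\begin{abstract}
A cellular automaton perturbed by a uniform noise of rate $\epsilon$ may remember its initial condition for some values of $\epsilon$ and forget it for others. We determine the sets of rates at which it can fail to be uniformly ergodic. Such a set is bounded away from $1$ and is $\Sigma_2$-computable, that is to say an effective countable union of closed sets. In dimension at least two these are the only obstructions. In dimension one we realize every such set which is also bounded away from $0$. For instance, some one-dimensional cellular automaton has several invariant measures for $\epsilon=1/2$ and is uniformly ergodic for every other $\epsilon>0$. The proof does not use the theorem of G\'acs. It builds a hierarchy of reliable computations which is continually recreated by the noise instead of being repaired, and which measures $\epsilon$ with unbounded precision.
\end{abstract}

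\maketitle
\tableofcontents

\section{Introduction}

A cellular automaton $F$ updates all the cells of a lattice with the same local rule. Suppose that, after every update, each cell is replaced with probability $\epsilon$ by a uniformly chosen symbol. This gives a family $(F_\epsilon)_{0<\epsilon\le1}$ of Markov chains, and we write $\M_\epsilon$ for the set of shift-invariant measures preserved by $F_\epsilon$. The basic problem is to understand how the long-term behavior depends on $\epsilon$.

Many automata forget their initial condition at every positive rate \cite{MST19}. Toom \cite{Toom80} found two-dimensional automata which do not. In dimension one this was conjectured to be impossible, until G\'acs \cite{Gacs86,Gacs01}, starting from ideas of Tsirelson \cite{Tsi78} and Kurdyumov \cite{Kur78}, constructed a counterexample (see also \cite{Gray01}). These examples remember information at small rates and forget it at rates close to $1$, which suggests the picture of a single threshold.

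Marsan and Sablik \cite{MS24} showed that the dependence on $\epsilon$ can be far less regular: every connected $\Pi_2$-computable compact set of measures is the set of accumulation points of $\M_\epsilon$, as $\epsilon\to0$, for some $F$. With T\"orm\"a \cite{MST25}, they then used the automaton of G\'acs to obtain at least two phase transitions, and they asked which sets can be written as $\{\epsilon: F_\epsilon\text{ is ergodic}\}$.

The closest later work we know is by Douglas and Mghirbi \cite{DM26}. They construct noisy circuits, together with disjoint windows of rates accumulating at $0$, such that information is stored on the $n$-th window exactly when a universal machine does not halt on $n$. Their selection of the window rests on classical preprints of theirs, which we know through the account in \cite{DM26}. The rates between the windows are left unclassified. Uncomputable phase diagrams are also known for the ground states of quantum Hamiltonians \cite{BCW21,PLC24}. In the present article the behavior is prescribed at \emph{every} rate, including all the transition points.

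In Section~\ref{sec:constraints} we record two obstructions. The set of rates at which $F_\epsilon$ is not uniformly ergodic is bounded away from $1$ and is $\Sigma_2$-computable. The same holds for the set of rates at which $\M_\epsilon$ is not a singleton.

The main result is the converse, proved in Section~\ref{sec:realization} (Theorem~\ref{thm:main}). For every $\Sigma_2$-computable set $\C$ whose closure lies in $(0,1)$, there is a one-dimensional cellular automaton such that $\M_\epsilon$ has several elements for $\epsilon\in\C$, and $F_\epsilon$ is uniformly ergodic for all the other rates in $(0,1]$. The set $\C$ can be a point, a Cantor set, or the rationals of an interval. In Section~\ref{sec:dimension} we allow $\C$ to accumulate at $0$ in dimension $d\ge2$, where the characterization is therefore complete (Theorem~\ref{thm:dim}).

There are two difficulties. First, the automaton has to compute reliably at all scales even when it is ergodic. The machinery which protects the computation must therefore be forgotten itself, whatever the initial configuration, and this is not what the construction of G\'acs provides. Second, the automaton has to measure $\epsilon$ exactly, although the measurement is biased by the very noise that it measures. We solve the first problem with a hierarchy of short-lived machines born at random positions. We solve the second by showing that their density grows strictly with $\epsilon$, at a rate which can be computed and inverted.

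Several ingredients are borrowed. The tower of increasingly reliable simulations, driven by a program which reads its own text, is due to Kurdyumov and G\'acs (see also \cite{DRS12}). Computations launched by a random symbol appear in \cite{HS18,MS24}. That one undisturbed round of voting forces agreement is a standard idea of distributed computing \cite{Lynch96}. We also use disagreement percolation \cite{BM94} and Russo's formula \cite{Russo81}. The proof is otherwise self-contained, and in particular it yields a counterexample to the positive rates conjecture without relying on \cite{Gacs86,Gacs01}.

One case is left open. In dimension one we do not know whether every admissible set $\C$ accumulating at $0$ can be realized. Our hierarchy consumes randomness at a fixed rate, and when $\epsilon$ is small we can only draw this randomness from a second dimension.

\section{Notion of ergodicity for perturbed cellular automata}

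\subsection{Uniform noise and trajectories}

Let $F$ be a cellular automaton on $\A^{\Z^d}$ with neighborhood $\mathcal N\subset[-r,r]^d$. A \define{site} is a point $z=(x,t)$ of $\Z^d\times\Z$. We use the norm $\|(x,t)\|=\max(|x|_\infty/r,|t|)$ and its closed balls $B(z,\varrho)$.

The \define{noise} $\omega$ gives independently to each site a uniform symbol of $\A$ and, with probability $\epsilon$, the mark \define{hit}. A \define{trajectory} with noise $\omega$ is a map $\eta:\Z^d\times\Z\to\A$ which equals the symbol of $\omega$ at the hit sites and follows the local rule of $F$ at the other sites. Every $\omega$ has a trajectory, by compactness. An initial condition is obtained by declaring that all the sites of time at most $0$ are hit. Hence a statement about all trajectories of all noises covers every initial condition.

A \define{path} of duration $s$ from $z$ is a sequence $z_0=z,\dots,z_s$ in which $z_{i+1}$ is one step earlier than $z_i$ and at distance $1$ from it. If two trajectories have the same noise at $z$ and differ at $z$, then $z$ is not hit and they differ at a neighbor one step earlier. Iterating gives a \define{path of disagreements}, which goes on as long as the two noises coincide.

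\subsection{Phase diagrams}

The chain $F_\epsilon$ is \define{uniformly ergodic} if there is a measure $\pi$ such that $\sup_x|F_\epsilon^t(x,C)-\pi(C)|\to0$ for every cylinder $C$. In that case $F_\epsilon$ is ergodic and $\M_\epsilon$ is a singleton.

\begin{defn}
Let $\NE(F)$ be the set of $\epsilon\in(0,1]$ such that $F_\epsilon$ is not uniformly ergodic. Let $\Coex(F)\subset\NE(F)$ be the set of $\epsilon\in(0,1]$ such that $\M_\epsilon$ has at least two elements.
\end{defn}

We say that the noise on a set \define{determines} $\eta(z)$ if all the trajectories whose noise coincides with $\omega$ on this set agree at $z$. The chain is \define{forgetful} if the probability that the noise on $B(0,\varrho)$ determines $\eta(0)$ tends to $1$ as $\varrho\to\infty$. A forgetful chain is uniformly ergodic. We use the same words for a layer of the alphabet which evolves autonomously.

\begin{lem}\label{lem:criterion}
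Let $d=1$. Suppose that, for some integer $\varrho\ge1$, the noise on $B(0,\varrho)$ fails to determine $\eta(0)$ with probability at most $1/(20r\varrho)$. Then the chain is forgetful.
\end{lem}

\begin{proof}
Suppose that the noise on $B(0,3j\varrho)$ does not determine $\eta(0)$. Keeping one site out of $3\varrho$ on a path of disagreements, we get $j$ sites whose disjoint balls of radius $\varrho$ do not determine them. There are at most $(7r\varrho)^{j-1}$ such sequences, so the probability is at most $(7/20)^{j-1}$.
\end{proof}

\section{Computability constraints}\label{sec:constraints}

\begin{defn}
A set $\C\subset(0,1]$ is \define{$\Sigma_2$-computable} if $\C=(0,1]\setminus\bigcap_{i}U_i$, where each $U_i\subset\R$ is a union of rational open intervals which an algorithm enumerates from $i$.
\end{defn}

\begin{prop}\label{prop:constraints}
For every cellular automaton $F$, the sets $\NE(F)$ and $\Coex(F)$ are $\Sigma_2$-computable and bounded away from $1$.
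\end{prop}

\begin{proof}
A path of disagreements of duration $s$ from the origin exists with probability at most $(|\mathcal N|(1-\epsilon))^s$. So $F_\epsilon$ is forgetful for $\epsilon>1-1/|\mathcal N|$.

The oscillation of $x\mapsto F^t_\epsilon(x,C)$ is non-increasing in $t$. Hence $F_\epsilon$ is uniformly ergodic if and only if, for every cylinder $C$ and every rational $\delta>0$, there is $t$ such that this oscillation is less than $\delta$. For given $C,\delta,t$, this is a finite system of strict inequalities between computable polynomials in $\epsilon$. This proves the claim for $\NE(F)$.

For $\Coex(F)$, replace $F^t_\epsilon(x,C)$ by its average over the times in $[0,t)$ and the translates of $C$ by $[0,t)^d$. If the oscillation of this average is less than $\delta$, any two elements of $\M_\epsilon$ differ by less than $\delta$ on $C$. If it is at least $\delta$ for all $t$, limit points of the averaged measures give two distinct elements of $\M_\epsilon$.
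\end{proof}

\section{Theorem of realization}\label{sec:realization}

\begin{thm}\label{thm:main}
Let $\C$ be a $\Sigma_2$-computable set whose closure is contained in $(0,1)$. There is a one-dimensional cellular automaton $F$ such that
\[
\NE(F)=\Coex(F)=\C .
\]
More precisely, $F_\epsilon$ is forgetful for every $\epsilon\in(0,1]\setminus\C$.
\end{thm}

\begin{cor}
Each of the following sets is exactly the set of positive rates at which some one-dimensional cellular automaton is not ergodic: $\{1/2\}$, $\Q\cap[1/4,3/4]$, and the middle-third Cantor set of $[1/3,2/3]$. There is also a one-dimensional automaton for which the set of rational $\epsilon$ such that $F_\epsilon$ is ergodic is $\Pi_2$-complete.
\end{cor}

\begin{proof}
The three sets are $\Sigma_2$-computable. For the last claim take $\C=\{1/2+1/(i+3):i\in A\}$, where $A\subset\mathbb N$ is $\Sigma_2$-complete.
\end{proof}

Fix rationals $0<a<b<1$ with $\C\subset[a,b]$, and put
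\[
\zeta=\min(a,1-b)/5,\qquad I=[a-2\zeta,b+2\zeta].
\]

\subsection{Main ideas}

\begin{itemize}
\item At each level $k$ there are finite machines, called \define{servers}. A server moves to the right while listening to the older servers that it crosses. It then moves to the left while displaying a message, and it disappears.
\item The servers of level $k$ simulate the cells of the servers of level $k+1$. Each simulated cell is passed through a series of committees, which vote by majority. Nothing is repaired: a damaged server is outvoted and soon disappears.
\item A server of level $0$ is born from a noise symbol. A server of level $k+1$ is born when $m$ servers of level $k$ are born at prescribed relative positions. This whole structure, the \define{control layer}, forgets its initial condition for every $\epsilon$.
\item The density of the servers of level $k$ is about $\exp(m^k\gamma(\epsilon))$, where $\gamma$ is computable and strictly increasing on $I$. So a server can estimate $\epsilon$ by counting the servers it meets.
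\item The memory lies in a second layer, made of \define{tokens}, which does not act on the control layer. Each level copies one bit from the level above, unless it \define{fires} and uses the bit $0$ instead. Infinitely many levels fire if $\epsilon\in I\setminus\C$, and only finitely many if $\epsilon\in\C$.
\end{itemize}

\begin{figure}[h]
\centering
\begin{tikzpicture}[scale=.42]
\draw[very thick] (0,0) node[below]{$o'$} -- (3,3);
\draw[very thick,dashed] (3,3) -- (0,6);
\draw[very thick,blue] (0.4,3.2) node[left]{$o$} -- (3.4,6.2);
\draw[very thick,blue,dashed] (3.4,6.2) -- (0.4,9.2);
\fill (1.6,4.4) circle (6pt);
\draw[->] (-2.5,0) -- (-2.5,9) node[left]{time};
\end{tikzpicture}
\caption{Two servers of the same level. Each listens on the solid part of its course and talks on the dashed part. The server born at $o$ reads the message of $o'$ at the marked point.}
\end{figure}

\subsection{Scales}

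An absolute integer constant $c\ge33$ is fixed in Section~\ref{sec:program}. Put
\[
m=10c+200,\quad \beta=100m^3,\quad n=4\beta,\quad J=20n,\quad \theta=\frac1{200(J+2)} .
\]
The integer $L$ is chosen last. All the inequalities below hold, uniformly in $k$, when $L$ is large enough. The radius of $F$ is $r=10L$. Define
\[
L_k=L^{m^k},\quad \rho_k=L_k^{m-1},\quad D_k=100\rho_k,\quad w_k=L_k^c,\quad T_0=1,\quad T_{k+1}=(J+2)D_kT_k,\quad \ell_k=JT_k .
\]
Thus $T_k=(100(J+2))^kL_k/L$. We write $[x,t]_k$ for the vector $(xL_k,tT_k)$, where $x$ and $t$ may be fractions. Its norm is at most $T_k\max(|x|/10,|t|)$. We use three sets of sites:
\begin{align*}
V_k&=\{[x,t]_k:0\le x,t\le\rho_k\},\\
W_k(z)&=\{z-[x,t]_k:|x|\le3,\ 1\le t<2\},&&\text{the \define{window} of }z,\\
N_k(z)&=\{z+[x,t]_k:|x|\le1/2,\ |t|\le\theta\},&&\text{the \define{vicinity} of }z.
\end{align*}
Note that $N_{k+1}(z)=\{z+[x,t]_k:|x|,|t|\le\rho_k/2\}$, and that
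\begin{equation}\label{eq:volumes}
|B(z,200\ell_k)|\le L_k^3,\qquad |B(z,200\ell_{k+1})|\le L_k^{2m+1},\qquad L_k^{2m-1}\le|V_k|\le L_k^{2m+1}.
\end{equation}
When the level $k$ is clear, we write $\rho,D,w,T$ for $\rho_k,D_k,w_k,T_k$, and $T'$ for $T_{k+1}$.

\subsection{The rule of level $k$}

A \define{node} of level $k$ has an \define{origin} $o\in\Z^2$, a \define{row} $j\in\{0,\dots,2D\}$, a \define{cell} $i\in\{0,\dots,\min(j,w)\}$, and a \define{content} of $O(\log L_k)$ bits. It sits at the site
\[
o+[\min(j,2D-j)-i,\ j]_k .
\]
At a given site, a node is thus described by $O(\log L_k)$ bits. There are three \define{classes} of nodes: \define{roots} ($j=0$, with no content), \define{listening} nodes ($1\le j\le D$) and \define{talking} nodes ($j>D$). The nodes with a given origin form a \define{server}, which we identify with this origin. The \define{parents} of a node are the nodes with the same origin, in row $j-1$, and in a cell $i'$ with $|i'-i|\le1$. They sit in its window.

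A \define{history} $X$ is a set of nodes, and $X(z)$ denotes those which sit at $z$. Two distinct nodes \define{conflict} if they have the same class and lie in each other's vicinity. To \define{filter} a history is to delete all the nodes involved in a conflict. Without conflicts, a window contains at most $g=12/\theta$ talking nodes.

A \define{candidate} of $X$ is a node of row $j\ge1$ such that $X$ contains exactly one parent of it in each admissible cell $i'$, and whose content is given by the local rule described next. We say that $X$ \define{obeys the rule at $z$} if the nodes of $X(z)$ other than roots are the candidates at $z$ which survive the filtering of the set of all candidates.

The successive rows of a server form an automaton of radius one. It simulates a fixed universal one-tape Turing machine $U$, each cell holding a block of $O(\log L_k)$ tape symbols. There are four phases.
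\begin{enumerate}
\item \emph{Growth}, up to row $w$. In row $w$ the tape is blank, except that cell $0$ holds the head, the number $k$ and a fixed string $\varpi$.
\item \emph{Recording}, in rows $w<j\le D-4w$. Cell $0$ looks at the talking nodes of its window whose cell is at most $L_k$. For each of them it notes the relative position of the origin, the cell, and the displayed bit (see (4)). If there are between $1$ and $g$ such items, they form a packet. A packet advances one cell per row and is written on the tape in the first free cell among $1,\dots,L_k^{32}$. It is lost if none is free. All the packets have arrived by row $D-3w$.
\item \emph{Computation}, in rows $D-3w<j\le D-2w$. The machine $U$ makes one step per row.
\item \emph{Display}. The later rows copy the previous one. Each cell \define{displays} the first bit of its block.
\end{enumerate}

Each node other than a root also carries $2g+2$ bits called \define{tokens}. They are not part of its content, and no content depends on them. Each token of a candidate is $0$, or a copy of a token in its window, or the AND or the OR of two such tokens, the choice being made by the contents. A cell has one displayed token, the head has one token, and each item of a moving or stored packet carries a copy of the token displayed by the recorded node. The machine $U$ has instructions which apply these operations to the tokens of the head and of the scanned cell. It can therefore evaluate a circuit of AND and OR gates on the recorded tokens in polynomial time.

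\subsection{Action of the servers}\label{sec:program}

We now describe the program run by a server $o$ of level $k$. It \define{hears} an origin $o'$ if its packets contain an item for each cell $0,\dots,L_k$ of $o'$. The bits of the first such items form the \define{message} of $o'$. A malformed message is read as empty.

For a site $z$ and a \define{stage} $0\le j\le2J+3$, the $j$-th \define{committee} of $z$ is the box
\[
V^j(z)=z+[0,jD]_k+V_k .
\]
The message of $o$ \define{lists}, for each pair $(j,z)$ with $o\in V^j(z)$, a set of nodes of level $k+1$ sitting at $z$. The program uses the following notions.
\begin{itemize}
\item $M^j_o(z)$ is the set of nodes at $z$ listed at stage $j$ by more than half of the origins of $V^j(z)$ that $o$ hears. The \define{majority value} of a token of such a node is $1$ if more than half of these origins list the node and display $1$ for this token, and is $0$ otherwise.
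\item For $z'\in W_{k+1}(z)$, let $j(z,z')$ be the integer $j$ such that the time from $z'$ to $z$ lies in $[(j+\frac12)DT,(j+\frac32)DT)$. We have $J<j\le2J+3$. The \define{view} of $z$ is the history $z'\mapsto M_o^{j(z,z')}(z')$ on $W_{k+1}(z)$.
\item The \define{count} of $o$ is the number of origins it hears in $o+[-\rho,-D]_k+V_k$. The first of them in lexicographic order is its \define{predecessor}.
\item The \define{sponsors} of a site $z$ are the $m$ sites $z+[2^iL_k^{c+2},-D]_k$, for $1\le i\le m$.
\end{itemize}

\subsubsection*{The message}
For stage $j\ge1$, the server filters the history $M^{j-1}_o$ and lists the result. The tokens receive their majority values.

For stage $0$, it forms at each site $z$ the candidates of level $k+1$ given by the view of $z$, and computes their tokens from the majority values. It also \define{proposes} a root at $z$ if it hears all the sponsors of $z$ and its count is at least $L_k^{22}$. It filters these candidates and roots, and lists the result.

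Because of the filtering, at most $12$ nodes are listed per stage. So the message and its tokens fit in the displays of the cells $1,\dots,L_k$. Unused displayed tokens are set to $0$.

\subsubsection*{The opinion}
A \define{beacon} is a talking node of cell $0$. The token it displays is the \define{opinion} of its server. The opinion of $o$ is given by the first case that applies:
\begin{enumerate}
\item it is $0$ if $o$ fires or has no predecessor;
\item if the view of the site $o$ contains a beacon of level $k+1$, it is the majority value of the token displayed by the first one;
\item otherwise it is the opinion of the predecessor.
\end{enumerate}
To decide whether it \define{fires}, the server runs $k$ steps of an algorithm $\mathcal T$ on the input $\varpi$. If the last step outputs a finite union of rational intervals, and if the count is positive, the server computes $m^{-k}\log(\text{count}/|V_k|)$ within $m^{-k}$, and fires when the result lies in this union. Otherwise it does not fire. The algorithm $\mathcal T$ is given in Section~\ref{sec:measure}, and no estimate before its definition depends on what it does.

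\subsubsection*{The constant $c$}
The string $\varpi$ contains the text of the program just described, the parameters $L,m,a,b$, and an index for $\C$. There is no circularity. The rule of level $k$ is a function of $(k,\varpi)$ which only performs single steps of $U$, and the program evaluates this function at $(k+1,\varpi)$.

The input of the program has length at most $L_k^{33}$. The only sites to examine are those named in the messages, those of their children, and one translate of each origin heard. So the running time on $U$, including the token circuits, is bounded by a polynomial in $L_k$ whose degree is absolute and whose coefficients do not depend on $k$ or $L$. We take $c\ge33$ larger than this degree. The computation then ends within $w_k$ steps on every input.

\subsection{The cellular automaton}

Let $Q=L^{\beta+2}$ and $\kappa=L^{26-2m}$. The state of the cell $x$ of $F$ consists of:
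\begin{itemize}
\item a \define{pad} in $\{0,\dots,Q-1\}$;
\item for each $y\in[x-L,x]$, two \define{slots}, which are empty or describe respectively a listening node and a talking node of level $0$ at $y$;
\item $2g+2$ tokens for each slot.
\end{itemize}
Pads and slots form the \define{control layer}. A cell is \define{valid} if its pad is $0$. The \define{load} at $x$ is the proportion of invalid cells in $[x+1,x+L]$.

A trajectory defines a history $X^0$ of level $0$. The listening and talking nodes at $(y,t)$, with their tokens, are those stored for $y$ at time $t$ in the first valid cell of $[y,y+L]$, if there is one. There is a root at $(y,t)$ if the pad of $y$ lies in $[1,\kappa Q]$ and the load at $y$ is at most $b+3\zeta$.

Since $T_0=1$, the filtered candidates of time $t+1$ depend only on $X^0$ at time $t$. The automaton $F$ writes them in the slots, with their tokens, and sets all the pads to $0$. Empty slots get null tokens. There is one exception: if the load at $x$ is outside $[a-\zeta,b+\zeta]$, the \define{gate} of $x$ is closed and all its new tokens are $0$.

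The control layer is autonomous. Moreover the pads, the gates and the roots of level $0$ are local functions of the noise.

The higher histories are defined by induction. Among the origins of $V^J(z)$, consider those for which $X^k$ has exactly one node in each cell $0,\dots,L_k$ of row $D+1$. Then $X^{k+1}(z)$ is the set of nodes at $z$ listed at stage $J$ by more than half of them. By induction, $X^k(z)$ depends only on the control layer on $B(z,2T_k)$.

\begin{defn}
The \define{zone} $Z_k(z)$ is the set of sites of $B(z,\ell_k)$ which are at least $5T_k$ earlier than $z$. A trajectory is \define{blank} at $z$ if $X^k$ is empty on $Z_k(z)$.

For $k\ge1$, the site $z$ is a \define{potential seed} of level $k$ if some trajectory, whose noise coincides with $\omega$ on $B(z,\ell_k)$, has a root of level $k$ at $z$. It is a \define{seed} if this trajectory can be chosen blank at $z$. For $k=0$, both words mean that there is a root at $z$. We denote by $\bar\lambda_k$ and $\lambda_k$ the probabilities that a given site is a potential seed and a seed.
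\end{defn}

These two properties depend only on the noise on $B(z,\ell_k)$, and they are decided by a finite search. So $\lambda_k$ is a polynomial in $\epsilon$ which can be computed from $k$ and $\varpi$. We say that level $k$ is \define{alive} if $\lambda_k|V_k|\ge L_k^{18}$.

\subsection{Errors}\label{sec:errors}

In this subsection $\epsilon\le b+4\zeta$ is fixed, and only the control layer is considered.

\begin{prop}\label{prop:levels}
Suppose that the levels $0,\dots,k-1$ are alive. One can define \define{faults} of level $k$ in a translation-invariant way, so that the event ``$z$ is a fault'' depends only on the noise on $B(z,\ell_k)$, and so that:
\begin{itemize}
\item[(H1)] if $z$ is not a fault, then $X^k$ obeys the rule at $z$ in every trajectory;
\item[(H2)] if $z$ is not a fault, two trajectories with the same noise on $B(z,\ell_k)$ and the same $X^k$ on $Z_k(z)$ have the same control layer on $B(z,2T_k)$;
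\item[(H3)] a site is a fault with probability at most $L_k^{-\beta}$, we have $\bar\lambda_k\le\frac12L_k^{27-2m}$, and two given distinct sites are both potential seeds with probability at most $\frac12L_k^{-7m/2}$.
\end{itemize}
\end{prop}

By (H2), if $z$ is not a fault, a trajectory which is blank at $z$ has a root at $z$ exactly when $z$ is a seed.

At level $0$, call $(y,t)$ a fault if the cells of $[y,y+L]$ at time $t$ are all hit, or if one of them is hit and valid. When $\epsilon\in[a,b]$, we also call it a fault if one of these cells was updated with a closed gate. By Hoeffding's inequality the probability is at most $(b+4\zeta)^{L+1}+(L+1)(Q^{-1}+2e^{-\zeta^2L/2})\le L^{-\beta}$. The other bounds in (H3) hold because a root needs a pad in $[1,\kappa Q]$. At a site which is not a fault, the nodes are read in an unhit cell, which gives (H1). Finally $X^0$ at time $t-5$ and the noise determine the control layer at time $t-4$, which gives (H2).

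We now assume (H1)--(H3) at level $k$. Faults, seeds and servers are of level $k$ unless another level is named. Level $k$ is not assumed to be alive before Lemma~\ref{lem:agreement}.

\subsubsection{Faults of level $k+1$}

Let $P$ be the set of sites occupied by a complete server of origin $0$, and let $P^1,P^2$ be its listening and talking parts. The \define{shadow} of a site $z$ is $z+S_k$, where
\[
S_k=\bigl(P\cup(-P)\cup(P^1-P^1)\cup(P^2-P^2)\bigr)+B(0,10\ell_k).
\]
The set $S_k$ is symmetric and is a union of thin strips, so that $|S_k|\le L_k^{m+c+2}$. Its times lie in $[-2.1DT,2.1DT]$. The sponsors of a site are not in each other's shadow, and their mutual distances exceed $10\ell_k$. Following parents back to a root, (H1) gives:
\begin{equation}\label{eq:empty}
\begin{gathered}
\text{if $B(z,T')$ contains no fault, then the origin of every node}\\
\text{of $B(z,10\ell_k)$ is a potential seed in the shadow of $z$.}
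\end{gathered}
\end{equation}

Fix a site $z_0=(x_0,t_0)$ and let $\Lambda=B(z_0,(J-1)T')$. A \define{collision} is a pair of distinct potential seeds of $\Lambda$ lying in each other's shadow. A time $s$ is \define{calm} if no member of a collision has time $s$, and no fault of $\Lambda$ has its time within $5DT$ of $s$. The site $z_0$ is a \define{fault of level $k+1$} unless all the following conditions hold.
\begin{itemize}
\item[(G1)] $\Lambda$ contains at most $L_k^4$ faults.
\item[(G2)] The shadow of each site of $\Lambda$ contains at most $L_k^4$ potential seeds.
\item[(G3)] At most $L_k^9$ sites belong to a collision.
\item[(G4)] Each translate of $V_k$ in $\Lambda$ contains at most $L_k^{29}$ potential seeds and at most $2\max(\lambda_k|V_k|,L_k^{18})$ seeds. If level $k$ is alive, it contains at least $\lambda_k|V_k|/2$ seeds.
\item[(G5)] Every interval of length $(J-2)DT$ in the time range of $\Lambda$ contains a calm interval of length $2DT$. Moreover $[t_0-(10+4n)T',t_0-10T']$ contains a calm interval of length $3T'$.
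\end{itemize}

\begin{lem}\label{lem:rare}
A site is a fault of level $k+1$ with probability at most $L_{k+1}^{-\beta}$.
\end{lem}

\begin{proof}
Partition $\Z^2$ into at most $L_k^3$ cosets of a rectangular lattice, so that two sites of a coset are more than $4\ell_k$ apart. Inside a coset, the events attached to different sites are independent.

If (G1) or (G2) fails, one coset contains $n$ of the faults or potential seeds in question. Since $|\Lambda|L_k^{-\beta}$ and $|S_k|\bar\lambda_k$ are at most $L_k^{-m/2}$, this has probability at most $L_k^{2m+5}L_k^{-nm/2}$. The Chernoff bound in each coset shows that (G4) fails with probability at most $e^{-L_k}$.

The expected number of collisions is at most
\begin{equation}\label{eq:collisions}
|\Lambda|\,|S_k|\,L_k^{-7m/2}\le L_k^{-m/2+c+3}\le \tfrac14L_k^{-m/3}.
\end{equation}
So, with probability at least $1-L_k^{-nm/3}$, there are no $n$ collisions at mutual distances greater than $2\ell_k$. By maximality, every collision then has a member within $2\ell_k$ of one of $2n$ fixed sites. Together with (G2), this gives (G3).

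By \eqref{eq:collisions}, a given interval fails to be calm with probability at most $L_k^{-m/3}$. These events are independent for intervals more than $12DT$ apart. Each of the two requirements of (G5) leaves room for $n$ such intervals. For the first one we take intervals with endpoints in $DT\Z$, and there are $O(J^2)$ families to consider. So (G5) fails with probability $O(J^2)L_k^{-nm/3}$. Since $L_k^{-nm/3}=L_{k+1}^{-4\beta/3}$, the lemma follows.
\end{proof}

\subsubsection{Sound servers}

Suppose that $z_0$ is not a fault of level $k+1$, and fix a trajectory. A site is \define{inner} if it is within $(J-5)T'$ of $z_0$, and \define{central} if it is within $(J-15)T'$.

An origin is \define{active} if it has a node at a site which is not a fault. It is \define{spurious} if one such node has a parent at a fault. Following parents shows that an active origin is a potential seed or is spurious. We also use the following terms.
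\begin{itemize}
\item A potential seed is \define{sound} if its shadow contains no fault, no other potential seed, and no spurious origin. A \define{sound server} is a sound seed.
\item An origin is \define{exceptional} if it is spurious or is a potential seed which is not sound.
\item An origin is \define{honest} if it has a talking node and there is no fault in its shadow.
\end{itemize}

\begin{lem}\label{lem:sound}
The following holds for inner origins.
\begin{enumerate}
\item At most $L_k^{13}$ of them are exceptional, and none of these has a calm time.
\item An active origin which is not exceptional is a sound server. A sound server has all its nodes, and in particular it is honest.
\item An honest origin $o$ displays the output of the program on the messages it hears. It hears only active origins. It hears the true message of every sound server $o'$ such that $o-o'=[x,t]_k$ with $|x|\le D/5$ and $0.3D\le t\le1.7D$.
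\end{enumerate}
\end{lem}

\begin{proof}
(1) A site which is not a fault carries at most two nodes besides a root, because of the filtering. By (G1) and \eqref{eq:volumes}, the faults of $\Lambda$ thus produce at most $L_k^8$ spurious origins. By (G2), the shadows of the faults and of the spurious origins contain at most $L_k^8+L_k^{12}$ potential seeds. With (G3) this gives the bound. An exceptional origin belongs to a collision or has a fault within time $5DT$, so its time is not calm.

(2) Let $o$ be a sound potential seed. A node in its zone would have an active origin, different from $o$, in the shadow of $o$. So the trajectory is blank at $o$, and there is a root at $o$ if and only if $o$ is a seed. If there is no root, (H1) shows that $o$ has no node at all.

If there is a root, we prove by induction on the rows that all the nodes are present. A candidate conflicting with a candidate of $o$ has its parents in the shadow of $o$, so its origin is active. Having the same class, this origin lies in the shadow of $o$, so it is $o$. But two candidates with the same origin never conflict.

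(3) By (H1), each node of $o$ has all its parents. So a talking node has among its ancestors all the nodes of the rows up to $D-w$, and the four phases have been carried out. The windows of cell $0$ contain no fault. They therefore contain at most $g$ talking nodes, all with active origins. A given cell of another server is seen in at most four rows. By (G4) and (1), fewer than $L_k^{32}$ packets are formed, and none is lost.

Finally, the listening line of $o$ meets the talking line of $o'$ in row $D-(x+t)/2$ of $o$, which is row $D+(t-x)/2$ of $o'$. These numbers lie in $[0.05D,0.95D]$ and $[1.05D,1.95D]$ respectively. The horizontal offset between the two servers changes by $[2,0]_k$ per row. So each of the cells $0,\dots,L_k$ of $o'$ passes through the window of cell $0$ of $o$ during the recording phase.
\end{proof}

The committees, the sponsors and the counting box on which the output of $o$ depends are all at offsets with $|x|\le5\rho$ and $|t-D|\le D/2+2\rho$. They are thus in the range of (3). If level $k$ is alive, each such committee contains at least $L_k^{17}$ sound servers. Hence \emph{the sound servers form a strict majority of the origins heard in it}. They also form a strict majority in the definition of $X^{k+1}$: any other origin counted there is exceptional, or has its cell $0$ of row $D+1$ on a fault.

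\subsubsection{Agreement}

\begin{lem}\label{lem:agreement}
Suppose that level $k$ is alive, and let $z$ be central.
\begin{enumerate}
\item At every stage $j\ge J$, every honest origin of $V^j(z)$ lists exactly $X^{k+1}(z)$.
\item $X^{k+1}$ obeys the rule at $z$. Apart from roots, the conclusion of \textup{(1)} holds at all stages.
\item If $X^{k+1}$ has a root at $z$, then some sound server of $V^0(z)$ proposes it.
\end{enumerate}
\end{lem}

\begin{proof}
We first observe that an agreement persists.

$(\ast)$ \emph{Fix a class and a stage $j$. Suppose that, for each $z'\in N_{k+1}(z)$, all the sound servers of $V^j(z')$ list the same set $Y(z')$ of nodes of this class, and that $Y$ has no conflict. Then, in this class, the honest origins list exactly $Y(z)$ at $z$ at all later stages.}

Indeed, filtering only deletes nodes. By induction on the stage, the majorities and the honest lists at each $z'$ are therefore subsets of $Y(z')$. So no node of $Y(z)$ is ever in conflict, and by induction again the majority and the honest lists at $z$ equal $Y(z)$.

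(1) Let $t$ be the time of $z$. By (G5), there is $j\in[1,J]$ such that all the times within $2\rho T$ of $t+(j-1)DT$ are calm. Let $z''$ be in the vicinity of a site of $N_{k+1}(z)$. Then $V^{j-1}(z'')$ contains no exceptional origin. So all the honest origins which consult this committee hear exactly the same messages from it, and compute the same set $M^{j-1}_o(z'')$. At stage $j$, the honest lists on $N_{k+1}(z)$ are therefore the restriction of a single filtered history. By $(\ast)$, all the honest lists at $z$ coincide from stage $j$ on. By the definition of $X^{k+1}$, their common value is $X^{k+1}(z)$.

(2) The proof of (1) applies to all the sites within $3T'$ of $z$. Views use stages larger than $J$. So the views computed by honest origins for the sites near $z$ coincide with $X^{k+1}$. At stage $0$, and apart from roots, they all list on $N_{k+1}(z)$ the filtered candidates of $X^{k+1}$. We conclude with $(\ast)$.

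(3) If no sound server lists the root at stage $0$, then no honest origin lists it at a later stage.
\end{proof}

This proves (H1) at level $k+1$. The next lemma gives (H2).

\begin{lem}\label{lem:slab}
Consider two trajectories for which $z_0$ is not a fault of level $k+1$, and which have the same seeds in $\Lambda$. Let $[s-3T',s]$ be an interval as in the second part of \textup{(G5)}, calm for both. Suppose that one of the following holds:
\begin{enumerate}
\item level $k$ is alive and the two histories $X^{k+1}$ coincide on $Z_{k+1}(z_0)$;
\item in both trajectories, all the honest origins of $\Lambda$ have an empty message.
\end{enumerate}
Then the two histories $X^k$ coincide on the \define{slab} of the sites within $(J-20)T'$ of $z_0$ whose time lies in $[s-3DT,s-2DT]$.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:sound}, the inner active origins with a calm time are exactly the seeds, and they have all their nodes. The content of a node of the slab is a function of the items recorded by its server. These come from servers whose times lie in $[s-10DT,s]$. It is therefore enough to show that these servers have the same messages in the two trajectories. In case (2) this is assumed.

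In case (1), the listed nodes other than roots are those of $X^{k+1}$, by Lemma~\ref{lem:agreement}(2). The roots listed at stage $0$ depend only on which origins are heard. The roots listed at stage $j\ge1$ depend only on the origins heard and on the roots that they list at stage $j-1$. Unwinding these at most $2J+3$ stages, we only meet origins less than $(3J+6)DT=3T'$ before $s$, hence with calm times. So the listed roots are a function of the set of seeds.
\end{proof}

Suppose in addition that the two noises coincide on $B(z_0,\ell_{k+1})$. The slab contains no fault, so (H2) at level $k$ shows that the control layers coincide on its middle row, up to the horizontal distance $(J-21)T'$. A path from $B(z_0,2T')$ reaches this row at horizontal distance at most $(14+4n)T'$ from $z_0$. Hence there is no disagreement in $B(z_0,2T')$. In case (1), this is (H2) at level $k+1$.

\subsubsection{Potential seeds of level $k+1$}

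Suppose that level $k$ is alive. Let $\bar G(z)$ be the event that all the sponsors of $z$ are potential seeds, and $G(z)$ the event that they are all seeds. By independence, their probabilities are $\bar\lambda_k^m$ and $\lambda_k^m$.

Let $\mathrm{Err}(z_0)$ be the event that $z_0$ is a fault of level $k+1$ or that $\Lambda$ contains a fault. It has probability at most $L_k^{-\beta/2}$. Outside this event there is no inner spurious origin, so Lemma~\ref{lem:agreement}(3) gives
\begin{equation}\label{eq:sponsors}
\{z\text{ is a potential seed of level }k+1\}\subset\bar G(z)\cup\mathrm{Err}(z).
\end{equation}
Hence $\bar\lambda_{k+1}\le\bar\lambda_k^m+L_k^{-\beta/2}\le\frac12L_{k+1}^{27-2m}$.

Now let $z\ne z'$. If $\|z-z'\|\le2\ell_k$, their sponsors form $m$ independent pairs of distinct sites, and $\bar G(z)\cap\bar G(z')$ has probability at most $2^{-m}L_{k+1}^{-7m/2}$. Otherwise, since the nonzero differences $2^i-2^j$ are all distinct, at most one sponsor of $z'$ is within $2\ell_k$ of a sponsor of $z$. The probability is then at most $\bar\lambda_k^{2m-1}$. In both cases
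\begin{equation}\label{eq:pairs}
P\bigl(\bar G(z)\cap\bar G(z')\bigr)\le\tfrac14L_{k+1}^{-7m/2}.
\end{equation}
With \eqref{eq:sponsors} and Lemma~\ref{lem:rare}, this proves (H3) at level $k+1$. The proof of Proposition~\ref{prop:levels} is complete.

\subsection{Forgetting the control layer}

\begin{prop}\label{prop:control}
The control layer is forgetful for every $\epsilon\in(0,1]$.
\end{prop}

\begin{proof}
\emph{Case 1: $\epsilon\le b+4\zeta$ and all the levels are alive.} With probability tending to $1$ as $k\to\infty$, there is no fault of level $k$ in $B(0,T_{k+1})$ and no potential seed of level $k$ in $S_k$. By \eqref{eq:empty}, every trajectory is then blank at $0$. By (H2), the control layer at $0$ is determined.

\emph{Case 2: $\epsilon\le b+4\zeta$ and $k$ is the first level which is not alive.} Suppose that $B(0,2T_{k+2})$ contains no fault of level $k$ or $k+1$. This fails with probability at most $L_k^{-\beta/2}$. In $B(0,T_{k+2})$, every origin of level $k$ with a talking node is honest. By (G4) and Lemma~\ref{lem:sound}, its count is at most $2L_k^{18}+L_k^{13}$, so it proposes no root.

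If such a server lists a node, then a server that it hears lists the same node at the previous stage, or lists a parent of it. Starting in $B(0,\ell_{k+1})$ and going back through at most $2D_{k+1}$ rows, we stay in $B(0,T_{k+2})$ and we reach a proposed root. This is impossible, so all the honest messages in $B(0,\ell_{k+1})$ are empty. By Lemma~\ref{lem:slab}(2) and the paragraph after it, the control layer at $0$ is determined. Lemma~\ref{lem:criterion} applies with $\varrho=3T_{k+2}$.

\emph{Case 3: $\epsilon>b+4\zeta$.} A given site is a root of level $0$ or a valid hit cell with probability at most $e^{-\zeta^2L/2}+Q^{-1}$. Suppose that $B(0,2D_0+2)$ contains no such site. A node stored in an unhit cell has a parent in $X^0$ one step earlier, and a chain of parents ends at a root. So the slots at $0$ are empty unless $0$ is hit. Lemma~\ref{lem:criterion} applies with $\varrho=3D_0$.
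\end{proof}

\subsection{Measuring the noise}\label{sec:measure}

\begin{prop}\label{prop:measure}
For $\epsilon\in I$, all the levels are alive, and
\[
L_k^{25-2m}\le\lambda_k\le\bar\lambda_k\le2\lambda_k,\qquad
\lambda_{k+1}=\lambda_k^m(1+e_k),\qquad
|e_k|,\ \Bigl|\frac{de_k}{d\epsilon}\Bigr|\le\frac1{L_k}.
\]
\end{prop}

\begin{proof}
On $I$ we have $\lambda_0=\bar\lambda_0=\epsilon\kappa\,p(\epsilon)$, where $p(\epsilon)$ is the probability that the load is at most $b+3\zeta$. Both $1-p$ and $p'$ are exponentially small in $L$. Assume the estimates on $e_j$ for $j<k$, and that $\bar\lambda_k\le2\lambda_k$. The recursion gives $\lambda_k\ge(\lambda_0/2)^{m^k}\ge L_k^{25-2m}$ and $|(\log\lambda_k)'|\le m^k/\zeta$. In particular level $k$ is alive. Near a site which is not a fault of level $k+1$, the honest counts exceed $L_k^{22}$.

Fix $z=z_0$. Let $\xi$ be the indicator that $z$ is a seed of level $k+1$, minus the indicator of $G(z)$. Then $e_k=E[\xi]/\lambda_k^m$.

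\emph{Step 1: a negligible event.} Let $\mathrm{Neg}$ be the union of:
\begin{itemize}
\item $\mathrm{Err}(z)$;
\item the events $\bar G(z)\cap\bar G(z')$ for $z'\in N_{k+1}(z)\setminus\{z\}$;
\item the event that $\bar G(z)$ holds but no trajectory with the noise $\omega$ on $B(z,\ell_{k+1})$ is blank at $z$ at level $k+1$.
\end{itemize}
In the last case, apply \eqref{eq:empty} at level $k+1$ to any trajectory of $\omega$. There must be a fault of level $k+1$ in $B(z,T_{k+2})$, or a potential seed of level $k+1$ in $(z+S_{k+1})\setminus\{z\}$. By \eqref{eq:sponsors} and \eqref{eq:pairs},
\[
P(\mathrm{Neg})\le L_{k+1}^{-2.3m}\le\lambda_k^m\,L_{k+1}^{-0.3m}.
\]

\emph{Step 2: collisions.} Let $\mathrm{Col}$ be the event that $\bar G(z)$ holds and $\Lambda$ contains a collision. There are three cases.
\begin{itemize}
\item Both members are farther than $2\ell_k$ from the sponsors. By \eqref{eq:collisions}, this contributes at most $\frac14\bar\lambda_k^mL_k^{-m/3}$.
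\item One member is within $2\ell_k$ of a sponsor and different from it. This contributes at most $mL_k^3\bar\lambda_k^{m-1}L_k^{-7m/2}$.
\item One member is a sponsor and the other is farther than $2\ell_k$ from all the sponsors. This contributes at most $m|S_k|\bar\lambda_k^{m+1}$.
\end{itemize}
Hence $P(\mathrm{Col})\le2^m\lambda_k^mL_k^{-m/3}$.

Outside $\mathrm{Neg}\cup\mathrm{Col}$, a trajectory has a root of level $k+1$ at $z$ if and only if $G(z)$ holds. Indeed, if $\bar G(z)$ fails, there is no root by \eqref{eq:sponsors}. If $\bar G(z)$ holds, all the inner potential seeds are sound. If a sponsor is not a seed, nobody hears it and there is no root. If all the sponsors are seeds, all the sound servers of $V^0(z)$ propose the root, no other root is proposed in its vicinity, and $(\ast)$ applies. In this last case a blank trajectory exists, so $z$ is a seed of level $k+1$.

It follows that $\xi=0$ outside $\mathrm{Neg}\cup\mathrm{Col}$, that $|e_k|\le L_k^{-m/4}$, and that $\bar\lambda_{k+1}\le2\lambda_{k+1}$.

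\emph{Step 3: few sites are pivotal.} For $y\in B(z,\ell_{k+1})$, let $\omega^y$ be the noise obtained by switching the mark ``hit'' at $y$. Its law is at most $1/\zeta$ times that of $\omega$. Call $y$ \define{sensitive} if $B(y,\ell_k)$ contains a potential seed for $\omega$ or for $\omega^y$. This depends only on the noise on $B(y,2\ell_k)$, and the expected number of sensitive sites is at most $L_k^{32}$. By the Chernoff bound in each coset, there are at most $L_k^{40}$ of them, except with probability $e^{-L_k}$.

We claim that \emph{if $y$ is not sensitive, and neither $\omega$ nor $\omega^y$ belongs to $\mathrm{Neg}$, then $\xi(\omega)=\xi(\omega^y)$.}

The two noises have the same potential seeds and the same seeds in $\Lambda$, and no fault there. So they have the same calm times. We may assume $\bar G(z)$, since otherwise $\xi=0$ for both. Choose for each noise a trajectory which is blank at $z$ at level $k+1$. By (H2) at level $k+1$, it suffices to show that these two trajectories have the same $X^{k+1}(z)$. We show that they have the same $X^k$ on $B(z,T')$.

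By Lemma~\ref{lem:slab}(1), their histories $X^k$ coincide on a slab. Suppose that they differ at a site $z'$ later than the slab.
\begin{itemize}
\item If the difference is not a root, (H1) gives an earlier difference in the window of a site of $N_k(z')$. In the norm, the horizontal displacement is then at most the time elapsed.
\item If it is a root, then $z'$ is a potential seed, so $y\notin B(z',\ell_k)$. By (H2), there is an earlier difference in $Z_k(z')$.
\end{itemize}
Start from a difference in $B(z,T')$ and iterate. By (G4), the second kind of step occurs at most $L_k^{30}$ times, and $L_k^{30}\ell_k\le T'$. No step is longer than the thickness $DT$ of the slab. So the sequence enters the slab, within distance $(13+4n)T'$ of $z$. This contradiction proves the claim.

\emph{Step 4: the derivative.} By Russo's formula, and by exchanging the roles of $\omega$ and $\omega^y$,
\[
\Bigl|\frac{d}{d\epsilon}E[\xi]\Bigr|\le2\sum_yP\bigl(\xi(\omega)\ne\xi(\omega^y)\bigr)\le\frac4\zeta\sum_yP\bigl(\xi(\omega)\ne0,\ \xi(\omega)\ne\xi(\omega^y)\bigr).
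\]
By Steps 1 to 3, the last sum is at most
\[
L_k^{40}P(\mathrm{Col})+L_{k+1}^3\Bigl(\frac2\zeta P(\mathrm{Neg})+e^{-L_k}\Bigr)\le\lambda_k^mL_k^{-3}.
\]
Finally $e_k'=E[\xi]'/\lambda_k^m-me_k(\log\lambda_k)'$, so that $|e_k'|\le1/L_k$.
\end{proof}

Consequently the limit
\[
\gamma(\epsilon)=\lim_{k\to\infty}m^{-k}\log\lambda_k(\epsilon)=\log\lambda_0(\epsilon)+\sum_{k\ge0}m^{-k-1}\log(1+e_k(\epsilon))
\]
exists on $I$, and the $k$-th term of the sequence is within $m^{-k}$ of it. So $\gamma$ is computable from $\varpi$. Differentiating the series gives $\gamma'\ge1/2$ on $I$.

Let $o$ be an honest origin of level $k$ which is not a fault of level $k+1$. By (G4) and Lemma~\ref{lem:sound}, its count is within a factor $4$ of $\lambda_k|V_k|$. So the number it uses to decide whether to fire is within $4m^{-k}$ of $\gamma(\epsilon)$. We can now define $\mathcal T$.

\begin{lem}\label{lem:firing}
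The algorithm $\mathcal T$ can be chosen so that the following holds for the honest origins of level $k$ which are not faults of level $k+1$.
\begin{enumerate}
\item If $\epsilon\in I\setminus\C$, there are infinitely many $k$ such that all of them fire, in every trajectory.
\item If $\epsilon\in\C$, then for all large $k$ none of them fires, in any trajectory.
\end{enumerate}
\end{lem}

\begin{proof}
Write $I\setminus\C=I\cap\bigcap_iU_i$, where we may assume that the sets $U_i$ decrease. Let $U_{i,s}$ be the union of the first $s$ intervals of $U_i$, and put
\[
f_i(x)=\sum_{s\ge1}2^{-s}\min\bigl(1,\mathrm{dist}(x,\R\setminus U_{i,s})\bigr).
\]
These functions are uniformly computable and $1$-Lipschitz, take values in $[0,1]$, and $f_i$ is positive exactly on $U_i$.

The algorithm treats the pairs $(i,l)\in\mathbb N^2$ one after the other. Since $\gamma$ is computable and $\gamma'\ge1/2$, it can find $\delta>0$ and a finite union $Y$ of rational intervals such that, for $\epsilon\in I$ and $|y-\gamma(\epsilon)|\le\delta$,
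\[
f_i(\epsilon)\in[2^{-l-1},2^{-l}]\ \Longrightarrow\ y\in Y\ \Longrightarrow\ f_i(\epsilon)\in[2^{-l-2},2^{-l+1}].
\]
It then outputs $Y$ at some step $k$ with $4m^{-k}\le\delta$, and goes on to the next pair. Each pair thus gets a level of its own.

If $\epsilon\in I\setminus\C$, the left condition holds for some $l$, for every $i$. If $\epsilon\in\C$, then $f_i(\epsilon)=0$ for large $i$, so the right condition holds for only finitely many pairs.
\end{proof}

\subsection{Transmission of the tokens}

In this subsection $\epsilon\in I$ and $\chi\in\{0,1\}$. When $\chi=1$ we assume that $\epsilon\in[a,b]$.

A \define{$\chi$-trajectory} is a space-time configuration whose control layer is that of a trajectory, and in which, at each unhit site, every token to which $F$ would give the value $\chi$ has the value $\chi$. A true trajectory is a $\chi$-trajectory. So is a configuration whose tokens are all forced to $\chi$ up to time $0$ and evolve normally afterwards.

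A token of a node of $X^0$ is \define{$\chi$-sure} if it equals $\chi$. A token of a node of $X^{k+1}(z)$ is \define{$\chi$-sure} if every sound server which lists this node at a stage $j\ge J$ displays it by a $\chi$-sure token in all its talking rows. By induction, a token at a site which is not a fault cannot be both $0$-sure and $1$-sure. We call a beacon $\chi$-sure if its displayed token is.

\begin{lem}\label{lem:tokens}
In a $\chi$-trajectory, consider a token of a node of level $k$ at a site $z$ which is not a fault of level $k$. Suppose that its rule returns $\chi$ when the $\chi$-sure tokens of the window are given the value $\chi$ and the others the value $1-\chi$. Then this token is $\chi$-sure. If $k\ge1$, all the honest origins of all the committees of $z$ display it by $\chi$-sure tokens.
\end{lem}

\begin{proof}
For $k=0$, the token is read in an unhit cell, whose gate is open if $\chi=1$. Assume the lemma at level $k$, and consider a token of level $k+1$. Inside an honest server of level $k$, the lemma applies to each copy and to each gate. Since the sound servers are a strict majority, the majority value of a token is $\chi$-sure as soon as they all display it by $\chi$-sure tokens. This holds for the $\chi$-sure tokens of the view. So the honest origins of stage $0$ display our token by $\chi$-sure tokens. The same follows for the later stages, one after the other.
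\end{proof}

A site $z$ is \define{$k$-clean} if $B(z,10T_{k+2})$ contains no fault of level $k$. This fails with probability at most $L_k^{3m^2-\beta}$. Consider the two statements
\begin{align*}
\mathsf B_k^\chi(z)&:\ \text{all the beacons of level $k$ in $B(z,3T_{k+1})$ are $\chi$-sure;}\\
\mathsf Z_k(z)&:\ \text{all the tokens of level $k$ in $B(z,10T_k)$ are $0$-sure.}
\end{align*}

\begin{lem}\label{lem:descent}
Consider a $\chi$-trajectory.
\begin{enumerate}
\item Let $z$ be $k$-, $(k+1)$- and $(k+2)$-clean. If $\chi=1$, suppose that no honest origin of level $k$ in $B(z,T_{k+2})$ fires. Then $\mathsf B^\chi_{k+1}(z)$ implies $\mathsf B^\chi_k(z)$.
\item Let $z$ be $k$- and $(k+1)$-clean, and let $\chi=0$. Then $\mathsf Z_{k+1}(z)$ and $\mathsf B^0_k(z)$ imply $\mathsf Z_k(z)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $o_0$ be the origin of a beacon of level $k$ in $B(z,3T_{k+1})$, and let $o_{i+1}$ be the predecessor of $o_i$. As long as these origins stay in $B(z,T_{k+2})$, they are honest, they have a predecessor, and their views coincide with $X^{k+1}$. We claim that one of them has a beacon of level $k+1$ in its window.

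Use the coordinates of level $k+1$, put $u([x,t]_{k+1})=x+t$, and write $\rho',D'$ for $\rho_{k+1},D_{k+1}$. From $o_i$ to $o_{i+1}$ neither coordinate increases, and $u$ decreases by a positive amount which is at most $2$ and is bounded below. Since $z$ is not a fault of level $k+2$, there is a sound server $o^*$ of level $k+1$ in
\[
o_0+[-D'/2-3\rho',\,-3D'/2]_{k+1}+V_{k+1}.
\]
Its beacons lie on the line $u=u^*$, where $u^*=u(o^*)+2D'\in[u(o_0)-3\rho',u(o_0)-\rho']$.

Take the first $i$ with $u(o_i)\le u^*+2$. Then $u(o_i)>u^*$, and $o_i$ is within $3\rho'T_{k+1}$ of $o_0$. One row of $o^*$ precedes $o_i$ by a time in $[1,2)$. Its index is within $4\rho'+2$ of $3D'/2$, so it is a talking row. Its beacon has horizontal offset in $[-1,2)$ from $o_i$, which proves the claim.

The opinion of $o_0$ is thus copied along the chain from a majority value of a beacon of level $k+1$ in $B(z,3T_{k+2})$, or from the constant $0$ of a server which fires. We conclude with Lemma~\ref{lem:tokens}.

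(2) The tokens of a node of $B(z,10T_k)$ are obtained, by operations which preserve $0$, from the displayed tokens recorded by its server. These are displayed by honest origins. The opinions among them are $0$-sure by $\mathsf B^0_k(z)$. Each of the others is the constant $0$ or represents a token of a node of $X^{k+1}$ within $4T_{k+1}$ of $z$, by Lemma~\ref{lem:agreement}(2). All the tokens in the window of this node are $0$-sure by $\mathsf Z_{k+1}(z)$. Lemma~\ref{lem:tokens}, applied at level $k+1$ and then at level $k$, gives the result.
\end{proof}

The last lemma says that the sites which are not clean do not percolate.

\begin{lem}\label{lem:percolation}
Let $a_k=100T_{k+2}$. Let $E_k(z)$ be the event that there is a path of duration $a_k$ from $z$, each site of which fails to be $j$-clean for some $j<k$. Then $P(E_k(z))\le L_k^{-\beta/2}$.
\end{lem}

\begin{proof}
The event $E_0(z)$ is empty. On a path realizing $E_{k+1}(z)$, pick $2m$ sites at time intervals of $10a_k$. For each of these sites $z'$, either $E_k(z')$ holds or $B(z',2a_k)$ contains a fault of level $k$. These $2m$ events are independent, and each has probability at most $2L_k^{-\beta/2}$. There are at most $L_k^{3m^3}$ choices for each site. Hence $P(E_{k+1}(z))\le(2L_k^{3m^3-\beta/2})^{2m}\le L_{k+1}^{-\beta/2}$.
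\end{proof}

\subsection{Conclusion}

We can now prove Theorem~\ref{thm:main}. By Proposition~\ref{prop:control}, the control layer on any fixed finite set is determined by the noise on a large ball, with probability close to $1$. To prove forgetfulness, it thus suffices to bound the probability of a long path of disagreements between two trajectories which have the same noise and the same control layer on a large ball.

\subsubsection*{The case $\epsilon\notin I$}
A path of disagreements between tokens only visits cells updated with an open gate. A gate is open with probability at most $e^{-\zeta^2L/2}$, and the gates at different times are independent. So a path of duration $s$ exists with probability at most $((2r+1)e^{-\zeta^2L/2})^s$, and $F_\epsilon$ is forgetful.

\subsubsection*{The case $\epsilon\in I\setminus\C$}
Let $K$ tend to infinity along the levels given by Lemma~\ref{lem:firing}(1). With probability tending to $1$, the following three events hold:
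\begin{itemize}
\item $E_{K-1}(0)$ does not occur;
\item all the sites of $B(0,a_{K-1})$ are $(K-1)$-, $K$- and $(K+1)$-clean;
\item there is no potential seed of level $K+1$ in $S_{K+1}$.
\end{itemize}
By \eqref{eq:empty}, no trajectory then has a node of level $K+1$ in $B(0,110T_{K+1})$.

Every path of duration $a_{K-1}$ from $0$ contains a site $z$ which is $k$-clean for all $k\le K+1$. In every trajectory, $\mathsf Z_{K+1}(z)$ holds because there is no such node near $z$, and $\mathsf B^0_K(z)$ holds because level $K$ fires. Lemma~\ref{lem:descent} then gives $\mathsf B^0_k(z)$ and $\mathsf Z_k(z)$ for $k=K,K-1,\dots,0$. By $\mathsf Z_0(z)$, all the tokens of the cell $z$ are $0$ unless $z$ is hit. So there is no disagreement at $z$, and $F_\epsilon$ is forgetful.

\subsubsection*{The case $\epsilon\in\C$}
Choose $k_0$ so large that Lemma~\ref{lem:firing}(2) applies to all $k\ge k_0$, and that a given site is $k$-clean for all $k\ge k_0$ with probability at least $0.9$.

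By Proposition~\ref{prop:control}, the control layer is almost surely a function of the past noise. For $\chi\in\{0,1\}$, let $\eta^\chi$ have this control layer, with all the tokens equal to $\chi$ at the times $t\le0$, and evolving according to $F_\epsilon$ afterwards. It is a $\chi$-trajectory. For $t\ge0$, it is the chain $F_\epsilon$ started from a shift-invariant measure. By induction on $k$, all the tokens of level $k$ at times at most $-3T_k$ are $\chi$-sure.

Let $t\ge0$ and suppose that $z=(0,t)$ is $k$-clean for all $k\ge k_0$. By \eqref{eq:empty}, there is almost surely some $K\ge k_0$ such that $T_{K+1}\ge t$ and $B(z,20T_{K+1})$ contains no node of level $K+1$. Take a beacon of level $K$ in $B(z,3T_{K+1})$, and follow the predecessors of its origin until the time is at most $-T_{K+1}$. These servers stay in $B(z,5T_{K+1})$. None of them fires or sees a beacon of level $K+1$, so the opinion is copied along the chain. The opinion of the last one is $\chi$-sure. By Lemma~\ref{lem:tokens}, $\mathsf B^\chi_K(z)$ holds. By Lemma~\ref{lem:descent}(1), so does $\mathsf B^\chi_{k_0}(z)$.

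Let $A^\chi(z)$ be the event that $z$ is not a fault of level $k_0+1$, and that all the beacons of the sound servers of level $k_0$ in $z+V_{k_0}$ are $\chi$-sure. We have shown that $\eta^\chi$ satisfies $A^\chi(0,t)$ with probability at least $0.9$, for every $t\ge0$. The events $A^0(z)$ and $A^1(z)$ are disjoint, since $z+V_{k_0}$ contains a sound server when $z$ is not a fault.

These events depend only on the configuration and the noise in a ball of fixed radius $\varrho$ around $z$. Let $h^\chi(x)$ be the probability of $A^\chi(0,\varrho+1)$ for the chain started from $x$ at time $0$. The functions $h^\chi$ are continuous and $h^0+h^1\le1$. Let $\mu^\chi$ be a limit point of the Ces\`aro means of the laws of $\eta^\chi(\cdot,t)$. Then $\mu^\chi\in\M_\epsilon$ and $\int h^\chi\,d\mu^\chi\ge0.9$. Hence $\mu^0\ne\mu^1$ and $\epsilon\in\Coex(F)$. This ends the proof of Theorem~\ref{thm:main}. \qed

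\section{Dependence on the dimension}\label{sec:dimension}

When $\epsilon$ is too small, the automaton of Section~\ref{sec:realization} lacks seeds. A second dimension can supply each line with fresh randomness at any rate. This allows us to prescribe the phase diagram in the zero-noise regime as well.

\begin{thm}\label{thm:dim}
Let $d\ge2$ and $\C\subset(0,1]$. The following are equivalent:
\begin{enumerate}
\item $\C$ is $\Sigma_2$-computable and bounded away from $1$;
\item $\C=\NE(G)$ for some cellular automaton $G$ on $\Z^d$;
\item $\C=\Coex(G)$ for some cellular automaton $G$ on $\Z^d$.
\end{enumerate}
When they hold, the same automaton can be used in \textup{(2)} and \textup{(3)}.
\end{thm}

\begin{proof}
By Proposition~\ref{prop:constraints}, each of (2) and (3) implies (1). Assume (1). The set $\C'=\{(1+\epsilon)/2:\epsilon\in\C\}$ is $\Sigma_2$-computable and its closure lies in $[1/2,1)$. Let $F$, with alphabet $\A$, be given by Theorem~\ref{thm:main} for $\C'$.

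The automaton $G$ has a main layer with alphabet $\A$, and a second layer with alphabet $\{0,1\}\times\A$. The second layer is shifted by one cell along the second axis at each step. If the symbol which arrives in a cell is $(1,v)$, the main layer of this cell becomes $v$. Otherwise it is updated by the rule of $F$ along the first axis.

Fix a line parallel to the first axis. A symbol arriving on this line is the one written by the last hit on its diagonal in space-time. Different sites of the line use different diagonals, and these hits lie outside the line. So the arriving symbols are uniform and independent, and they are independent of the hits on the line. The main layer of the line therefore evolves exactly as $F$ with a uniform noise of rate
\[
\epsilon+\frac{1-\epsilon}2=\frac{1+\epsilon}2 .
\]

If $\epsilon\notin\C$, then $F_{(1+\epsilon)/2}$ is forgetful. Each arriving symbol is almost surely determined by finitely many noise variables, so $G_\epsilon$ is forgetful too.

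If $\epsilon\in\C$, let $\mu^0\ne\mu^1$ be shift-invariant measures preserved by $F_{(1+\epsilon)/2}$. Start $G_\epsilon$ with independent lines of law $\mu^\chi$ and an independent uniform second layer. The arriving symbols are again uniform and independent, so each line has law $\mu^\chi$ at all times. Limit points of the Ces\`aro means give two distinct shift-invariant measures preserved by $G_\epsilon$.
\end{proof}

\begin{rem}
For instance, there is a two-dimensional cellular automaton which has several invariant measures at every rational rate in $(0,1/2)$ and is uniformly ergodic at every other positive rate. Every rate in $[0,1/2]$ is then a limit of rates of both kinds.
\end{rem}

\end{document}
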